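\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\HH{\mathbf{H}}
\def\OO{\mathcal{O}}
\def\nn{\mathfrak{n}}

\title[Length spectra, scissors congruence and congruence subgroups]{The length spectra of hyperbolic $3$-manifolds, scissors congruence and congruence subgroups}
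\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is not known whether closed hyperbolic $3$-manifolds with the same complex length spectrum must be commensurable. By twisting the spectrum with Galois conjugates of traces, and with congruence conditions on traces, we give affirmative answers to three related questions: {\em Can two manifolds with the same complex length spectrum be cut into the same pieces?}, {\em Is the Bloch invariant determined by geodesics which do not come from totally geodesic surfaces?}, and {\em Does the complex length spectrum of an arithmetic manifold detect whether it is congruence?} The first two answers hold for all closed hyperbolic $3$-manifolds, arithmetic or not.
\end{abstract}

\maketitle

\section{Introduction}

The closed geodesics of a hyperbolic $3$-manifold $M$ record much of its geometry, and it is an old problem to say how much. Each closed geodesic has a length $\ell$ and a holonomy angle $\theta$. The numbers $\ell+i\theta$ attached to the primitive geodesics, listed with multiplicity, form the \textit{complex length spectrum} of $M$. This does not determine $M$ up to isometry \cite{Vi,Sun}. Reid \cite{R} proved that it determines the commensurability class when $M$ is arithmetic, and Chinburg, Hamilton, Long and Reid \cite{CHLR} showed that the angles are then unnecessary. Linowitz, Meyer and Pollack \cite{LMP} studied how much of this information is carried by the geodesics on totally geodesic surfaces.

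\textit{What survives without arithmeticity?}
Reid's question, whether the spectrum always determines the commensurability class, remains open. Futer and Millichap \cite{FM} have shown that incommensurable manifolds can share arbitrarily long initial segments of their spectra. In general one knows that the complex length spectrum determines the invariant trace field, the volume and the eta invariant \cite{Mil}. A finer invariant, which is constant up to rational multiples on a commensurability class, is the \textit{Bloch invariant} $\beta(M)$ of Neumann and Yang \cite{NY}. It has one real coordinate for each complex place of the trace field, and the volume is just one of these coordinates.

The Bloch invariant governs cutting and pasting. Two closed hyperbolic $3$-manifolds are \textit{scissors congruent} if they can be cut into finitely many compact geodesic polyhedra in such a way that the two collections of pieces are matched by isometries. Pairs obtained by Sunada's method have this property, being assembled from copies of a single fundamental polyhedron. So we ask: \textit{Are manifolds with the same spectrum always made of the same pieces?}

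\begin{mainthm}\label{thm:scissors}
Two closed orientable hyperbolic $3$-manifolds with the same complex length spectrum are scissors congruent. It is enough that the spectra agree when each holonomy angle is recorded only up to sign.
\end{mainthm}

Theorem \ref{thm:scissors} would follow from either of two open statements. One is a positive answer to Reid's question. The other is the conjecture that the volume of a hyperbolic $3$-manifold determines its scissors congruence class (see \cite{N98,N11}), a form of Hilbert's third problem which amounts to the linear independence of values of the dilogarithm. Our proof needs no independence statement, because it reads the volumes of the Galois conjugates of the holonomy representation directly from the geodesics.

In the spirit of \cite{LMP} one can ask which geodesics are responsible: \textit{Are the geodesics coming from totally geodesic surfaces needed?} Such geodesics have angle $0$ or $\pi$. They can be discarded, along with nearly all the others. In the next statement $m_M(\ell,\theta)$ is the number of oriented closed geodesics of complex length $\ell+i\theta$, where an $n$-fold iterate is counted with weight $1/n$, and $\overline{\Z}$ is the ring of all algebraic integers.

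\begin{mainthm}\label{thm:bloch}
Let $M_1$ and $M_2$ be closed oriented hyperbolic $3$-manifolds. Choose $d\geq1$ so that both fundamental groups are conjugate into $\PSL_2(\overline{\Z}[1/d])$, and let $q$ be any positive integer. Suppose that $m_{M_1}(\ell,\theta)=m_{M_2}(\ell,\theta)$ whenever
\begin{enumerate}
\item $\theta\not\equiv 0,\pi \pmod{2\pi}$, and
\item $2\cosh(\ell+i\theta)-2\in q\,\overline{\Z}[1/d]$.
\end{enumerate}
Then $\beta(M_1)=\beta(M_2)$. In particular $M_1$ and $M_2$ have the same volume and are scissors congruent.
\end{mainthm}

Taking $q=1$ shows that the complex length spectrum determines the Bloch invariant. At the other extreme, strong approximation and the Chebotarev theorem for geodesics show that the proportion of geodesics satisfying (2) tends to $0$ as $q$ runs through the primes.

The analytic tools used for Theorems \ref{thm:scissors} and \ref{thm:bloch} are not new. Millson \cite{Mil} expressed the eta invariant in terms of closed geodesics, and M\"uller \cite{Mul} and Spilioti \cite{Spi} developed the trace formula for non-unitary twists. The imaginary part of a twisted eta invariant was studied by Gilkey \cite{Gil}, Braverman and Kappeler \cite{BK}, and Ma and Zhang \cite{MZ}, and its relation to regulators on $K_3$ appears in work of Jones and Westbury \cite{JW}. Applying Galois automorphisms to traces obtained from lengths is standard in the arithmetic case \cite{R,CHLR}. To our knowledge, the new step is to combine the two: the character of a Galois conjugate representation is a function of the complex length, so isospectral manifolds remain isospectral after twisting by it.

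These theorems recover a volume at each complex place of the trace field. There is an analogue at the finite places. It bears on the arithmetic case, where Theorem \ref{thm:scissors} already follows from \cite{R,CHLR} and the problem is to look inside a commensurability class: \textit{Can a congruence manifold share its spectrum with a noncongruence one?} For an arithmetic manifold $M$, let $e(M)$ be the index of $\pi_1(M)$ in the smallest congruence group containing it.

\begin{mainthm}\label{thm:congruence}
If $M_1$ and $M_2$ are closed oriented arithmetic hyperbolic $3$-manifolds with the same complex length spectrum, then $e(M_1)=e(M_2)$. In particular, if one is congruence then so is the other. The same holds for closed orientable arithmetic hyperbolic surfaces with the same length spectrum.
\end{mainthm}

The closest earlier result that we know is due to Katz and McReynolds \cite{KM}. Under some hypotheses, they describe the manifolds isospectral to a principal congruence surface, and these are again principal congruence surfaces. Our proof shows that the $p$-adic distribution of traces has a singularity at $2$ whose size gives the index of the congruence closure.

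We do not answer Reid's question. Nor do we know whether Theorem \ref{thm:scissors} holds for cusped manifolds, or when the angles are forgotten altogether.

\section{Notation}

Except where surfaces are mentioned, $M=\HH^3/\Gamma$ is a closed, connected, oriented hyperbolic $3$-manifold. We write $\rho_M\colon\Gamma\to\PSL_2(\C)$ for the inclusion and $\widetilde\Gamma$ for the preimage of $\Gamma$ in $\SL_2(\C)$. By Mostow rigidity we may assume that $\widetilde\Gamma\subset\SL_2(\OO_K[1/d])$ for a number field $K\subset\C$ and an integer $d\geq1$.

Every $\gamma\neq1$ in $\Gamma$ is conjugate in $\PSL_2(\C)$ to
\[
g_{\ell,\theta}=\pm\begin{pmatrix}e^{(\ell+i\theta)/2}&0\\0&e^{-(\ell+i\theta)/2}\end{pmatrix}
\]
for a unique $\ell=\ell(\gamma)>0$ and $\theta=\theta(\gamma)\in\R/2\pi\Z$. Thus
\begin{equation}\label{eq:trace}
\tr^2\gamma=2+2\cosh(\ell+i\theta).
\end{equation}
The centralizer of $\gamma$ in $\Gamma$ is infinite cyclic, and $n(\gamma)$ denotes the index of $\langle\gamma\rangle$ in it. Then $m_M(\ell,\theta)=\sum 1/n(\gamma)$, the sum being over the conjugacy classes $[\gamma]$ of complex length $\ell+i\theta$. The complex length spectrum determines $m_M$. With angles recorded only up to sign, it determines $m_M(\ell,\theta)+m_M(\ell,-\theta)$.

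We write $\Aut(\C)$ for the group of all field automorphisms of $\C$, and $c$ for complex conjugation. If $\rho\colon\Gamma\to\PSL_2(\C)$ is a homomorphism and $\tau\in\Aut(\C)$, then $\tau\rho$ is obtained by applying $\tau$ to the matrix entries. The representation $\Ad\rho$ on $\mathfrak{sl}_2(\C)$ has character $\tr^2\rho(\gamma)-1$. The \textit{volume} of $\rho$ is
\[
\vol(\rho)=\int_M f^*(d\!\vol_{\HH^3}),
\]
where $f\colon\HH^3\to\HH^3$ is any smooth $\rho$-equivariant map. It does not depend on $f$, and $\vol(\rho_M)=\vol(M)$.

\section{Constructing the Bloch invariant}

This section collects the facts about scissors congruence that we need. Full accounts are in \cite{Dup,N98,NY}.

For a subfield $K$ of $\C$, the \textit{pre-Bloch group} $\mathcal P(K)$ is generated by symbols $[z]$ with $z\in K\setminus\{0,1\}$, subject to the five-term relation among the cross-ratios of five points of $\mathbf P^1(K)$. The \textit{Bloch group} $\mathcal B(K)$ is the kernel of the map $[z]\mapsto z\wedge(1-z)$. Conventions for these groups differ by torsion, which will not matter. The Bloch--Wigner dilogarithm $D(z)$ is the signed volume of the ideal tetrahedron with cross-ratio $z$, and it defines a homomorphism $D\colon\mathcal P(\C)\to\R$.

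Triangulate $M$ and order the vertices, so that the fundamental cycle is $\sum_j\epsilon_j\Delta_j$ with $\epsilon_j=\pm1$. Given $\rho\colon\Gamma\to\PSL_2(K)$, choose a $\rho$-equivariant map from the vertices of the lifted triangulation to $\mathbf P^1(K)$ which is injective on each simplex. Let $z_j$ be the cross-ratio of the four points assigned to a lift of $\Delta_j$. Then $\sum_j\epsilon_j[z_j]$ defines an element of $\mathcal B(K)\otimes\Q$. Its image $\beta(\rho)\in\mathcal B(\C)$ does not depend on the choices, and $D(\beta(\rho))=\vol(\rho)$ (see \cite{NY,Dup}). The Bloch invariant of $M$ is $\beta(M)=\beta(\rho_M)$.

Applying $\tau\in\Aut(\C)$ to the chosen points of $\mathbf P^1(K)$ gives an admissible choice for $\tau\rho_M$. Hence
\begin{equation}\label{eq:regulator}
D(\tau\beta(M))=\vol(\tau\rho_M).
\end{equation}

\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}
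\item \textup{(Dupont--Sah \cite{DS}, Suslin \cite{Sus}.)} The groups $\mathcal P(\C)$ and $\mathcal B(\C)$ are uniquely divisible.
\item \textup{(Dupont--Sah \cite{DS} and Zylev; see \cite{Dup,N98}.)} The scissors congruence group of $\HH^3$ is the quotient of $\mathcal P(\C)$ by the elements $y+cy$, and the class of $M$ is the image of $\beta(M)$. Closed manifolds with the same class are scissors congruent.
\item \textup{(Borel \cite{Bo77}, Bloch, Suslin \cite{Sus}; see \cite{NY}.)} Let $K$ be a number field and $x\in\mathcal B(K)\otimes\Q$. If $D(\tau x)=0$ for every embedding $\tau\colon K\to\C$, then $x=0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:criterion}
Let $M_1$ and $M_2$ be closed oriented hyperbolic $3$-manifolds.
\begin{enumerate}
\item If $\vol(\tau\rho_{M_1})=\vol(\tau\rho_{M_2})$ for every $\tau\in\Aut(\C)$, then $\beta(M_1)=\beta(M_2)$.
\item If $\vol(\tau\rho_{M_1})-\vol(\tau c\rho_{M_1})=\vol(\tau\rho_{M_2})-\vol(\tau c\rho_{M_2})$ for every $\tau\in\Aut(\C)$, then $M_1$ and $M_2$ are scissors congruent.
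\end{enumerate}
\end{cor}

\begin{proof}
Put $x=\beta(M_1)-\beta(M_2)$. Both $x$ and $cx$ come from $\mathcal B(K)\otimes\Q$ for some number field $K$, and every embedding of $K$ extends to an automorphism of $\C$. By \eqref{eq:regulator} and Theorem \ref{thm:known}(3), the hypothesis of (1) gives $x=0$, and that of (2) gives $x-cx=0$. In the latter case $y=x/2$ satisfies $y=cy$ by unique divisibility. Thus $x=y+cy$, and Theorem \ref{thm:known}(2) applies.
\end{proof}

\section{Geometry Background}

Let $F$ be a complex vector bundle with a connection $\nabla$ over an oriented Riemannian $3$-manifold. The \textit{odd signature operator} acts on $F$-valued forms of even degree by
\[
A_\nabla\phi=(-1)^p(*\nabla-\nabla*)\phi\qquad(\phi\text{ of degree }2p).
\]
It is an operator of Dirac type, and it is formally self-adjoint if $\nabla$ is unitary. It changes sign when the orientation is reversed. If $\nabla$ is the flat connection associated to a representation $\sigma\colon\Gamma\to\GL(V)$ on a finite-dimensional complex vector space, we write $A_\sigma$ for $A_\nabla$ and put
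\[
\Theta_\sigma(t)=\Tr\bigl(A_\sigma e^{-tA_\sigma^2}\bigr)\qquad(t>0).
\]
We do not assume that $\sigma$ is unitary. The operator $A_\sigma^2$ has the principal symbol of the Laplacian, so its heat operator exists and has a smooth kernel.

The following is a form of the twisted trace formula of \cite{Mil,Mul,Spi}. We need only its shape, so we include the proof.

\begin{prop}\label{prop:traceformula}
There are functions $J_t(\ell,\theta)$, independent of $M$ and $\sigma$, such that $J_t(\ell,-\theta)=-J_t(\ell,\theta)$ and
\[
\Theta_\sigma(t)=\sum_{[\gamma]\neq1}\frac{\ell(\gamma)}{n(\gamma)}\,\tr\sigma(\gamma)\,J_t(\ell(\gamma),\theta(\gamma)).
\]
The sum converges absolutely for every $t>0$.
\end{prop}

\begin{proof}
Let $A$ be the untwisted operator on $\HH^3$, so that $A^2$ is the Hodge Laplacian, and let $K_t(x,y)$ be the kernel of $Ae^{-tA^2}$. The heat kernel on $\HH^3$ and its derivatives satisfy Gaussian bounds in the distance between $x$ and $y$ (see \cite{Don,Mul}).

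Forms on $M$ with values in the flat bundle are $V$-valued forms on $\HH^3$ satisfying $\phi(\gamma x)=(\gamma_*\otimes\sigma(\gamma))\phi(x)$, and $A_\sigma$ acts on them as $A\otimes1$. Since $\Gamma$ is cocompact, word length is comparable with displacement. Hence $\|\sigma(\gamma)\|$ grows at most exponentially with the displacement of $\gamma$, and $\phi$ has at most exponential growth. We may therefore apply $e^{-tA^2}\otimes1$ to $\phi$. The result is equivariant and solves the heat equation, so it equals $e^{-tA_\sigma^2}\phi$. It follows that $A_\sigma e^{-tA_\sigma^2}$ has kernel $\sum_\gamma K_t(x,\gamma y)\gamma_*\otimes\sigma(\gamma)$. If $\mathcal F$ is a compact fundamental domain, then
\begin{equation}\label{eq:pretrace}
\Theta_\sigma(t)=\sum_{\gamma\in\Gamma}\tr\sigma(\gamma)\int_{\mathcal F}k_t(\gamma,x)\,dx,
\qquad k_t(g,x)=\tr\bigl(K_t(x,gx)\,g_*\bigr),
\end{equation}
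and the Gaussian bounds give absolute convergence.

Let $h$ be an isometry of $\HH^3$, and let $\epsilon(h)=\pm1$ according as $h$ preserves or reverses orientation. Then $h_*Ah_*^{-1}=\epsilon(h)A$, so
\begin{equation}\label{eq:symmetry}
k_t(hgh^{-1},hx)=\epsilon(h)\,k_t(g,x).
\end{equation}
Taking $g=1$ and $h$ a reflection fixing $x$ shows that the identity contributes nothing to \eqref{eq:pretrace}.

Let $J_t(\ell,\theta)$ be the integral of $k_t(g_{\ell,\theta},\cdot)$ over the region between two planes perpendicular to the axis of $g_{\ell,\theta}$ at distance $1$. By \eqref{eq:symmetry} the integrand is invariant under translations along the axis. The centralizer of $\gamma\neq1$ in $\Gamma$ has as a fundamental domain such a region of width $\ell(\gamma)/n(\gamma)$. Grouping \eqref{eq:pretrace} into conjugacy classes and unfolding therefore gives the stated formula.

Finally, reflection in a plane containing the axis preserves the region and conjugates $g_{\ell,\theta}$ to $g_{\ell,-\theta}$. So $J_t$ is odd in $\theta$, by \eqref{eq:symmetry}.
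\end{proof}

In particular,
\begin{equation}\label{eq:vanishing}
J_t(\ell,0)=J_t(\ell,\pi)=0.
\end{equation}
If $\gamma\neq1$ lies in the fundamental group of an immersed totally geodesic surface, then it preserves a hyperbolic plane. That plane contains the axis of $\gamma$, so $\theta(\gamma)$ is $0$ or $\pi$. Geodesics coming from totally geodesic surfaces therefore contribute nothing to $\Theta_\sigma$.

\section{Twisting eta invariants by Galois conjugates}

On a closed manifold, $A_\nabla$ differs from a self-adjoint elliptic operator by a bundle endomorphism. Its spectrum thus consists of eigenvalues $\lambda$ of finite algebraic multiplicity $m(\lambda)$, which lie in a strip $|\im\lambda|\leq C$ and have a counting function of polynomial growth. For $\re s$ large, put
\[
\eta(\nabla,s)=\sum_{\re\lambda>0}\bigl(m(\lambda)-m(-\lambda)\bigr)\lambda^{-s}.
\]
The next theorem is due to Atiyah, Patodi and Singer \cite{APS} for unitary connections, and to Gilkey \cite{Gil} in general; see also \cite{MZ}. We state it in dimension $3$, where only the constant term of the Hirzebruch $L$-form contributes.

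\begin{thm}\label{thm:gilkey}
The function $\eta(\nabla,s)$ continues meromorphically to $\C$ and is regular at $s=0$. Write $\eta(\nabla)=\eta(\nabla,0)$. There is a universal real constant $\kappa\neq0$ with the following property. If $\nabla^0$ and $\nabla^0+\omega$ are any two connections on a complex vector bundle over a closed oriented Riemannian $3$-manifold $M$, and $R^u$ is the curvature of $\nabla^0+u\omega$, then
\[
\eta(\nabla^0+\omega)-\eta(\nabla^0)-\kappa\int_0^1\!\!\int_M\tr(\omega\wedge R^u)\,du\ \in\ \Z.
\]
\end{thm}

We write $\eta(\sigma)$ for the eta invariant of the flat connection associated to $\sigma$.

\begin{lem}\label{lem:imaginary}
There is a universal real constant $\kappa'\neq0$ such that
\[
\im\eta(\alpha\otimes\Ad\rho)=\kappa'\,\dim\alpha\,\vol(\rho)
\]
for every homomorphism $\rho\colon\Gamma\to\PSL_2(\C)$ and every finite-dimensional unitary representation $\alpha$ of $\Gamma$.
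\end{lem}

\begin{proof}
Identify $\HH^3$ with $\PSL_2(\C)/\mathrm{PSU}(2)$. The trivial bundle $\HH^3\times\mathfrak{sl}_2(\C)$ carries a $\PSL_2(\C)$-invariant Hermitian metric. Its trivial connection is the sum of a unitary connection and an invariant $1$-form $\omega_0$ with values in self-adjoint endomorphisms. The tangent space at the base point consists of the traceless Hermitian matrices $X$, and there $\omega_0(X)=\ad X$.

The halves $X_1,X_2,X_3$ of the Pauli matrices form an orthonormal basis of this tangent space. We have $[X_2,X_3]=iX_1$, and $\ad X_1$ has eigenvalues $0,\pm1$. So
\[
\tr(\omega_0^3)(X_1,X_2,X_3)=3\tr\bigl(\ad X_1\,\ad[X_2,X_3]\bigr)=6i.
\]
By invariance, $\tr(\omega_0^3)=\pm6i\,d\!\vol_{\HH^3}$, with a fixed sign.

Pull the metric back by a smooth $\rho$-equivariant map $f$, and tensor with $\alpha$. The flat connection of $\alpha\otimes\Ad\rho$ then becomes $\nabla^0+\omega$, where $\nabla^0$ is unitary and $\omega=1\otimes f^*\omega_0$ is self-adjoint. The skew-adjoint and self-adjoint parts of the flatness equation are $R^0+\omega^2=0$ and $\nabla^0\omega=0$. Hence $R^u=(u^2-1)\omega^2$, and
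\[
\int_0^1\!\!\int_M\tr(\omega\wedge R^u)\,du=-\frac23\int_M\tr(\omega^3)=\mp4i\,\dim\alpha\,\vol(\rho).
\]
Since $A_{\nabla^0}$ is self-adjoint, $\eta(\nabla^0)$ is real. The lemma follows on taking imaginary parts in Theorem \ref{thm:gilkey}.
\end{proof}

\begin{lem}\label{lem:heat}
For $j=1,\dots,r$, let $\sigma_j$ be a finite-dimensional representation of the fundamental group of a closed oriented hyperbolic $3$-manifold $M_j$, and let $a_j\in\C$. If $\sum_ja_j\Theta_{\sigma_j}(t)=0$ for all $t>0$, then $\sum_ja_j\eta(\sigma_j)=0$.
\end{lem}

\begin{proof}
The operator $T=A_\sigma e^{-tA_\sigma^2}$ is smoothing and commutes with $A_\sigma$. Its generalized eigenspaces for nonzero eigenvalues are finite-dimensional and invariant under $A_\sigma$, so they are spanned by generalized eigenvectors of $A_\sigma$. Conversely, $T$ has the single eigenvalue $\lambda e^{-t\lambda^2}$ on the generalized $\lambda$-eigenspace of $A_\sigma$. Lidskii's theorem therefore gives
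\[
\Theta_\sigma(t)=\sum_\lambda m(\lambda)\,\lambda e^{-t\lambda^2}.
\]

Let $m_j$ be the multiplicity function of $A_{\sigma_j}$, and put $b(\lambda)=\sum_ja_j(m_j(\lambda)-m_j(-\lambda))$. The hypothesis says that
\[
\sum b(\lambda)\,\lambda e^{-t\lambda^2}=0\qquad(t>0),
\]
where the sum runs over one member of each pair $\pm\lambda\neq0$. The exponents $\lambda^2$ are distinct, and their real parts tend to $+\infty$.

Suppose that $b$ is not identically zero, and let $x$ be the least value of $\re\lambda^2$ with $b(\lambda)\neq0$. Multiply the sum by $e^{tx}$ and let $t\to\infty$. The terms with $\re\lambda^2>x$ have sum tending to $0$. The others form a nonzero trigonometric polynomial in $t$, which does not tend to $0$. This is a contradiction, so $b=0$. Thus $\sum_ja_j\eta(\sigma_j,s)$ vanishes for $\re s$ large, and hence at $s=0$.
\end{proof}

Call $\psi\colon\Gamma\to\R$ a \textit{weight} if it is a class function which factors through a finite quotient of $\Gamma$ and satisfies $\psi(\gamma^{-1})=\psi(\gamma)$. For a weight $\psi$ and $\tau\in\Aut(\C)$, define
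\begin{equation}\label{eq:S}
S_{M,\tau,\psi}(t)=\sum_{[\gamma]\neq1}\frac{\ell(\gamma)}{n(\gamma)}\,\psi(\gamma)\,\tau(\tr^2\gamma-1)\,J_t(\ell(\gamma),\theta(\gamma)).
\end{equation}
The following result is the key to Theorems \ref{thm:scissors} and \ref{thm:bloch}.

\begin{thm}\label{thm:relations}
For $j=1,\dots,r$, let $M_j$ be a closed oriented hyperbolic $3$-manifold, $\psi_j$ a weight on its fundamental group, $\tau_j\in\Aut(\C)$ and $a_j\in\R$. If $\sum_ja_jS_{M_j,\tau_j,\psi_j}(t)=0$ for all $t>0$, then
\[
\sum_ja_j\,\psi_j(1)\vol(\tau_j\rho_{M_j})=0.
\]
\end{thm}

\begin{proof}
Write $\psi_j=\sum_\alpha c_{j,\alpha}\tr\alpha$, where $\alpha$ runs over the irreducible unitary representations of a finite quotient through which $\psi_j$ factors. Since $\psi_j$ is real and invariant under inversion, the coefficients $c_{j,\alpha}$ are real. Also $\sum_\alpha c_{j,\alpha}\dim\alpha=\psi_j(1)$.

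The character of $\Ad(\tau_j\rho_{M_j})$ is $\gamma\mapsto\tau_j(\tr^2\gamma-1)$. So Proposition \ref{prop:traceformula} shows that \eqref{eq:S} converges absolutely and that
\[
S_{M_j,\tau_j,\psi_j}=\sum_\alpha c_{j,\alpha}\,\Theta_{\alpha\otimes\Ad(\tau_j\rho_{M_j})}.
\]
Lemma \ref{lem:heat} now gives $\sum_{j,\alpha}a_jc_{j,\alpha}\,\eta(\alpha\otimes\Ad(\tau_j\rho_{M_j}))=0$. Take imaginary parts and apply Lemma \ref{lem:imaginary}.
\end{proof}

\section{Proof of Theorem \ref{thm:scissors}}

Orient $M_1$ and $M_2$, and suppose that their complex length spectra agree up to the signs of the angles. Fix $\tau\in\Aut(\C)$, and use the constant weight $1$. By \eqref{eq:trace},
\[
\tr^2\gamma-\overline{\tr^2\gamma}=4i\sinh\ell(\gamma)\sin\theta(\gamma).
\]
So for any $M$ we have
\[
S_{M,\tau,1}(t)-S_{M,\tau c,1}(t)=\sum_{(\ell,\theta)}m_M(\ell,\theta)\,\ell\;\tau(4i\sinh\ell\sin\theta)\,J_t(\ell,\theta).
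\]
Both $\tau(4i\sinh\ell\sin\theta)$ and $J_t(\ell,\theta)$ are odd in $\theta$, so their product is even. We may therefore replace $m_M(\ell,\theta)$ in this sum by $\frac12(m_M(\ell,\theta)+m_M(\ell,-\theta))$, which is the same for $M_1$ and $M_2$. Hence
\[
S_{M_1,\tau,1}-S_{M_1,\tau c,1}-S_{M_2,\tau,1}+S_{M_2,\tau c,1}=0.
\]
Theorem \ref{thm:relations} turns this into
\[
\vol(\tau\rho_{M_1})-\vol(\tau c\rho_{M_1})=\vol(\tau\rho_{M_2})-\vol(\tau c\rho_{M_2}).
\]
Since $\tau$ was arbitrary, Corollary \ref{cor:criterion}(2) shows that $M_1$ and $M_2$ are scissors congruent. \qed

\section{Proof of Theorem \ref{thm:bloch}}

Write $M_j=\HH^3/\Gamma_j$. Both groups are finitely generated, so after conjugation they lie in $\PSL_2(R)$, where $R=\OO_K[1/d]$ for some number field $K$. Define $\psi_j\colon\Gamma_j\to\R$ by
\[
\psi_j(\gamma)=\begin{cases}1&\text{if }\tr^2\gamma-4\in qR,\\0&\text{otherwise.}\end{cases}
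\]
This is a class function which is invariant under inversion, and it factors through the image of $\Gamma_j$ in the finite group $\SL_2(R/qR)/\{\pm1\}$. So it is a weight, and $\psi_j(1)=1$. We have $K\cap q\overline{\Z}[1/d]=qR$. By \eqref{eq:trace}, a nontrivial $\gamma$ therefore has $\psi_j(\gamma)=1$ exactly when its complex length satisfies condition (2) of the theorem.

By \eqref{eq:vanishing}, for every $\tau\in\Aut(\C)$,
\[
S_{M_j,\tau,\psi_j}(t)=\sum m_{M_j}(\ell,\theta)\,\ell\;\tau\bigl(1+2\cosh(\ell+i\theta)\bigr)\,J_t(\ell,\theta),
\]
where the sum is over the pairs $(\ell,\theta)$ satisfying both (1) and (2). By hypothesis this sum is the same for $j=1$ and $j=2$. Theorem \ref{thm:relations} gives $\vol(\tau\rho_{M_1})=\vol(\tau\rho_{M_2})$ for every $\tau$, and so $\beta(M_1)=\beta(M_2)$ by Corollary \ref{cor:criterion}(1). Equality of volumes is the case where $\tau$ is the identity, and scissors congruence follows from Theorem \ref{thm:known}(2). \qed

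\section{Proof of Theorem \ref{thm:congruence}}

We begin with a local statement. It is an elementary case of the principle behind Shalika's germ expansion, that the value of a function at the identity can be recovered from its orbital integrals. For a quaternion algebra $B$ over a number field $k$ and a finite place $v$, let $B_v^1$ be the group of elements of reduced norm $1$ in $B\otimes_kk_v$, and write $\tr$ for the reduced trace.

\begin{prop}\label{prop:germ}
Let $S$ be a finite set of finite places of $k$, and let $dg$ be a Haar measure on $G_S=\prod_{v\in S}B_v^1$. Let $f$ be a locally constant, compactly supported function on $G_S$. If
\[
\int_{G_S}f(g)\,\phi(\tr g)\,dg=0
\]
for every locally constant function $\phi$ on $\prod_{v\in S}k_v$, then $f(1)=0$.
\end{prop}

\begin{proof}
Fix $v\in S$, a nontrivial additive character $\mathbf e_v$ of $k_v$, and a compact open neighborhood $W_v$ of $2$ in $k_v$ which does not contain $-2$. For $\xi\in k_v$, put
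\[
\phi_{v,\xi}(t)=\mathbf 1_{W_v}(t)\,\mathbf e_v(\xi(t-2)).
\]
We claim that there is a function $w_v(\xi)$, nonzero for all large $|\xi|$, such that every locally constant, compactly supported $f_v$ on $B_v^1$ satisfies
\begin{equation}\label{eq:stationary}
\int_{B_v^1}f_v(g)\,\phi_{v,\xi}(\tr g)\,dg=f_v(1)\,w_v(\xi)
\end{equation}
once $|\xi|$ is large enough in terms of $f_v$.

The derivative of the trace at $g$ is $X\mapsto\tr(gX)$, where $X$ runs over the elements of trace $0$. It vanishes identically only for $g=\pm1$. So if $f_v(1)=0$, the trace is a submersion on the support of $f_v(g)\mathbf 1_{W_v}(\tr g)$. The image of the measure $f_v(g)\mathbf 1_{W_v}(\tr g)\,dg$ then has a locally constant, compactly supported density, whose Fourier transform vanishes for large $|\xi|$. This proves \eqref{eq:stationary} when $f_v(1)=0$.

By linearity it remains to find one compact open neighborhood $N$ of $1$ for which the integral with $f_v=\mathbf 1_N$ is nonzero for all large $|\xi|$. On elements $Y$ of trace $0$, the square $Y^2$ is a scalar, and $Y\mapsto Y^2$ is a nondegenerate ternary quadratic form. The map
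\[
Y\longmapsto g=\bigl(\sqrt{1+Y^2/4}+Y/2\bigr)^2
\]
is an analytic chart for $B_v^1$ near $1$, in which $\tr g-2=Y^2$. Let $N$ be the image of a lattice $L$, chosen so small that $\tr N\subset W_v$ and that $dg$ is a constant multiple of $dY$ on $L$. The integral is then a positive constant times the Gauss integral $\int_L\mathbf e_v(\xi Y^2)\,dY$. For large $|\xi|$, this has absolute value a positive constant times $|\xi|^{-3/2}$ (see \cite{Weil}). The claim follows.

The function $f$ is a finite sum of products $\prod_vf_v$. Taking $\phi=\prod_v\phi_{v,\xi_v}$ with every $|\xi_v|$ large, we obtain $f(1)\prod_vw_v(\xi_v)=0$.
\end{proof}

Next we recall some facts about arithmetic groups, for which we refer to \cite[Chapters 3, 7 and 8]{MR}. Let $M$ be a closed arithmetic hyperbolic $3$-manifold or surface, with fundamental group $\Gamma$, invariant trace field $k=\Q(\tr^2\gamma:\gamma\in\Gamma)$ and invariant quaternion algebra $B$. Put $\Lambda=\widetilde\Gamma\cap B$ and $\Gamma^1=\Lambda/\{\pm1\}$. For $x\in\widetilde\Gamma$ we have $(\tr x)x=x^2+1\in B$, and $\tr x\neq0$ because $\Gamma$ is torsion-free. Hence
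\begin{equation}\label{eq:lambda}
\Lambda=\{x\in\widetilde\Gamma:\tr x\in k\}.
\end{equation}
Thus $\Gamma^1$ is a normal subgroup of $\Gamma$ containing all squares, and so it has finite index. The group $\Lambda$ has finite index in the norm one group $\OO^1$ of a maximal order $\OO$ of $B$. A group commensurable with $\Gamma$ is \textit{congruence} if it contains the image of $\OO^1(\nn)=\{x\in\OO^1:x\equiv1\bmod\nn\OO\}$ for some nonzero ideal $\nn$ of $\OO_k$.

By strong approximation, $\OO^1$ is dense in $\widehat\OO^1=\prod_v\OO_v^1$. So the closure $U$ of $\Lambda$ in $\widehat\OO^1$ is open, and $\Lambda^c=\OO^1\cap U$ satisfies $[\OO^1:\Lambda^c]=[\widehat\OO^1:U]$. The group $\Gamma$ normalizes $\Lambda^c$, and together they generate the smallest congruence group containing $\Gamma$. Since $\widetilde\Gamma\cap\Lambda^c=\Lambda$, we have $e(M)=[\Lambda^c:\Lambda]$. Therefore
\begin{equation}\label{eq:index}
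[\Gamma:\Gamma^1]\,\vol(M)=V_B\,[\widehat\OO^1:U]\,e(M),
\end{equation}
where $V_B$ is the covolume of $\OO^1/\{\pm1\}$. By the volume formula \cite{Bo81}, $V_B$ depends only on $k$ and $B$.

We now prove Theorem \ref{thm:congruence}.

Attach a subscript $j=1,2$ to each of the objects above. The two manifolds have the same volume, by Theorem \ref{thm:bloch} in dimension $3$ and by Huber's theorem for surfaces. Their spectra determine the numbers $\tr^2\gamma$, so they have the same field $k$. By \eqref{eq:lambda}, $\Lambda_1$ and $\Lambda_2$ have the same set of traces.

As in \cite{R}, the algebras $B_1$ and $B_2$ are isomorphic over $k$. Indeed, their ramification at the real places is fixed by arithmeticity. At a finite place $v$ the closure of $\Lambda_j$ is open, so $B_j$ splits at $v$ if and only if $t^2-4$ is a nonzero square in $k_v$ for some $t\in\tr\Lambda_j$. We identify the two algebras and call them $B$.

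Choose a finite set $S$ of finite places so large that, for $j=1,2$, the group $U_j$ is the product of its projection $U_{j,S}\subset G_S$ and of the groups $\OO_{j,v}^1$ with $v\notin S$. The maximal orders of $B\otimes_kk_v$ are all conjugate, and conjugation preserves Haar measure on $B_v^1$. So we may normalize $dg$ to give $\prod_{v\in S}\OO_{j,v}^1$ measure $1$ for both values of $j$. Put
\[
f_j=[\widehat\OO_j^1:U_j]\cdot\mathbf 1_{U_{j,S}},
\]
so that $f_j\,dg$ is the Haar probability measure of $U_{j,S}$.

Let $\phi$ be a locally constant function on $\prod_{v\in S}k_v$, in which $k$ is embedded diagonally. For $\gamma\in\Gamma_j$ with trace $\pm t$, put
\[
\Phi_j(\gamma)=\begin{cases}\frac12(\phi(t)+\phi(-t))&\text{if }t\in k,\\0&\text{otherwise.}\end{cases}
\]
This is a class function. For a suitable $\nn$ it is invariant under translation by the image of $\Lambda_j\cap\OO_j^1(\nn)$, so it factors through a finite quotient of $\Gamma_j$. Since $-1\in\Lambda_j$ and $\Lambda_j$ is dense in $U_{j,S}$, its mean over that quotient is
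\begin{equation}\label{eq:mean}
\frac1{[\Gamma_j:\Gamma_j^1]}\int_{G_S}f_j(g)\,\phi(\tr g)\,dg.
\end{equation}

We use the Chebotarev theorem for closed geodesics \cite{PP}: for a class function on a finite quotient of $\Gamma_j$, the average over the primitive closed geodesics of length at most $x$ tends, as $x\to\infty$, to the mean over the quotient. The value $\Phi_j(\gamma)$ depends only on $\tr^2\gamma$, in the same way for both groups. The averages over geodesics are therefore equal, and \eqref{eq:mean} is the same for $j=1$ and $j=2$.

Taking $\phi=1$ gives $[\Gamma_1:\Gamma_1^1]=[\Gamma_2:\Gamma_2^1]$. It follows that $f_1-f_2$ satisfies the hypothesis of Proposition \ref{prop:germ}. Hence $f_1(1)=f_2(1)$, that is, $[\widehat\OO_1^1:U_1]=[\widehat\OO_2^1:U_2]$. Every factor in \eqref{eq:index} other than $e(M)$ is now known to be the same for $M_1$ and $M_2$. Therefore $e(M_1)=e(M_2)$. \qed

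\end{document}
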